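\documentclass[11pt,leqno]{article}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{theorem}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
{\theorembodyfont{\rmfamily}\newtheorem{oss}[teo]{Remark}}

\numberwithin{equation}{section}

\newcommand{\cvd}{\hfill$\square$\par\bigskip}
\newcommand{\proof}[1]{\noindent\textsc{Proof#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}

\title{The Optimal Degree in the Nash--Tognoli Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study how large the degree of the equations must be in the
Nash--Tognoli theorem. We prove that a closed $m$-dimensional
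submanifold of $[-1,1]^n$ with reach at least $\rho$, $0<\rho\leq 1$, is
isotopic to a nonsingular real algebraic set with equations of degree at
most $C(n)/\rho$, and that this order is optimal. The result holds in the
whole range $n>2m$ of the Nash--Tognoli theorem and also in every odd
codimension. In the remaining cases it holds with one more variable, in
which the degree is bounded. The equations are obtained by blurring a
vector-valued mask and applying a threshold which is itself an algebraic set.
\end{abstract}

\section{Introduction}\label{intro}

Every closed smooth manifold can be described by polynomial equations.
Seifert \cite{Sei} showed that a closed hypersurface of $\R^n$ can be
moved slightly onto a nonsingular algebraic one. For a submanifold of
dimension $m$, with $n>2m$, Nash \cite{Nash} obtained a component of an
algebraic set, and Tognoli \cite{Tog} obtained an entire nonsingular
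algebraic set. Akbulut and King \cite{AK92} removed the restriction on
$n$ at the price of one additional variable. Banecki \cite{Ban} has
recently shown that this variable is not needed.

These theorems give no information on the degree of the equations. Our
problem is to estimate this degree from the geometry of the submanifold.
The natural parameter is the reach $\rho$, that is the thickness of the
largest tubular neighbourhood. We prove that, for submanifolds of a fixed
cube, the degree needed is of order exactly $1/\rho$. This holds whenever
$n>2m$ or the codimension is odd. For an even codimension not larger than
$m$ we obtain the same bound in $\R^{n+1}$, with bounded degree in the
additional variable.

For hypersurfaces the problem was posed by Lerario and Stecconi
\cite{LS}, see also \cite[Section~5]{Yom}. They obtained a polynomial of
degree $O(\rho^{-2})$ whose zero set is correct inside a given ball, and a
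separate estimate for the zero set in all of $\R^n$. They also treat
preimages of a given semialgebraic set under a given map, in terms of a
condition number of the map. Related bounds on Betti numbers are in
\cite{BLT}. For general submanifolds of higher codimension we know of no
earlier explicit dependence of the degree on the reach. The difficulty is
that a submanifold of codimension $k$ is usually not a transverse
intersection of $k$ hypersurfaces, and a system of more than $k$ equations
does not survive approximation.

Our approach is suggested by the analysis of photolithography due to
Rondi and Santosa \cite{RS}. There a planar mask is convolved with a kernel
whose Fourier transform has compact support, and the resulting intensity
is compared with a threshold. They show that, if the width of the kernel is
a fixed small fraction of the scale of the mask, then the intensity crosses
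the threshold with a definite slope. Hence the printed curve is a graph
over the boundary of the mask and has the same topology
\cite[Lemma~2.2 and Theorem~4.2]{RS}. We read the bandwidth as a degree, as in
the classical theory of trigonometric approximation. To reach higher
codimension we let the mask take values in $\R^N$ and we replace the
threshold value by an algebraic subset of $\R^N$. The main new fact is that
\emph{finitely many} such thresholds serve for all submanifolds, however
large and complicated. Its proof uses the uniform null-homotopies of Ferry
and Weinberger \cite{FW}, see also \cite{CDMW}, and the qualitative theorems
of \cite{AK81} and \cite{Ban}, which we apply only finitely many times. As in
Tognoli's proof, a cobordism obstruction is handled by adding an
algebraic set and removing it at the end.

In Section~\ref{model} we formulate the problem and introduce masks and
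thresholds. Section~\ref{prelsec} collects the algebraic and topological
tools. In Section~\ref{dirsec} we study the set printed by a blurred mask. In
Section~\ref{mainsec} we construct the thresholds,
Theorem~\ref{thresholdteo}, and we prove the degree bound,
Theorem~\ref{finalteo}, and its optimality. Section~\ref{discsec} explains
what remains open.

\section{Description of the degree problem}\label{model}

We first fix the terminology, then we state the problem, and finally we
describe the printing model by which we solve it.

\subsection{Submanifolds and their equations}

Throughout, $n\geq 2$, $1\leq k\leq n$ and $m=n-k$. Smooth means
$C^\infty$. A \emph{closed submanifold} is smooth, nonempty, compact and
without boundary. It need not be connected or orientable, but all its
components have the same dimension. We denote by $B_r(E)$ the open
$r$-neighbourhood of a set $E$, and $B_r=B_r(0)$. For
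$R=(R_1,\ldots,R_n)$ we set
$$Q(R)=[-R_1,R_1]\times\cdots\times[-R_n,R_n].$$
Unless otherwise stated, $c$ and $C$ are positive constants depending on $n$
only, which may change from line to line.

A closed submanifold $M\subset\R^n$ has \emph{reach} at least $\rho$ if every
$x\in B_\rho(M)$ has a unique nearest point $\pi_M(x)$ in $M$, see \cite{Fed}.
In this case $(p,v)\mapsto p+v$ is a diffeomorphism from the set of normal
vectors of length less than $\rho$ onto $B_\rho(M)$, and the shape operator
$S_v$ of a normal vector $v$ has norm at most $|v|/\rho$. If $\xi$ is a smooth
normal field with $|\xi|<\rho$, its \emph{graph}
$$M_\xi=\{p+\xi(p)\,:\ p\in M\}$$
is isotopic to $M$ through the submanifolds $M_{t\xi}$, $0\leq t\leq 1$.

We say that real polynomials $g_1,\ldots,g_l$ are \emph{nonsingular
equations} for a submanifold of codimension $k$ if their common zero set in
the whole of $\R^n$ is that submanifold, and their Jacobian matrix has rank $k$
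at each of its points. The submanifold is then a nonsingular real algebraic
set in the sense of \cite[Section~3.3]{BCR}.

\subsection{The degree problem}

For $0<\rho\leq 1$, let $d_{n,k}(\rho)$ be the least $d$ with the following
property: every closed submanifold of $\R^n$ of codimension $k$, contained in
$[-1,1]^n$ and with reach at least $\rho$, is isotopic in $\R^n$ to one having
nonsingular equations of degree at most $d$. The problem is to find the order
of $d_{n,k}(\rho)$ as $\rho\to 0^+$.

We call the pair $(n,k)$ \emph{admissible} if $k$ is odd or $n<2k$. The
second condition is the same as $n>2m$. We shall prove that, for every
admissible pair,
\begin{equation}\label{answer}
\frac{c}{\rho}\leq d_{n,k}(\rho)\leq\frac{C}{\rho},\qquad 0<\rho\leq 1.
\end{equation}
Notice that if $(n,k)$ is not admissible, then $(n+1,k+1)$ is.

\subsection{Masks and thresholds}

For a closed submanifold $M\subset\R^n$ and a smooth map $F$ on $\R^n$, let
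$$\|F\|_M=\sup_{\R^n}|F|+\sup_{\R^n}|DF|+
\sup_{p\in M,\ x\neq p}\frac{|DF(x)-DF(p)|}{|x-p|}.$$
Clearly $\|F\|_M\leq C\|F\|_{C^2}$ and $\|FG\|_M\leq C\|F\|_M\|G\|_M$. Once
$DF$ is bounded, only points $x$ close to $p$ matter in the last supremum.

Let $Z\subset\R^N$ and $\Lambda\geq 1$. We say that a smooth map
$F:\R^n\to\R^N$ is a \emph{$\Lambda$-mask for $M$ with threshold $Z$} if
$F(M)\subset Z$, $\|F\|_M\leq\Lambda$ and
\begin{equation}\label{slope}
\dist(F(x),Z)\geq\Lambda^{-1}\min\{1,\dist(x,M)\}
\quad\text{for any }x\in\R^n.
\end{equation}
In particular $F^{-1}(Z)=M$. Inequality \eqref{slope} plays the role of the
lower bound on the slope in \cite{RS}.

\begin{oss}\label{diffeooss}
Let $\psi$ and $\Psi$ be diffeomorphisms of $\R^n$ and $\R^N$, equal to the
identity outside compact sets. By the chain rule,
$\Psi\circ F\circ\psi^{-1}$ is a $\Lambda'$-mask for $\psi(M)$ with threshold
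$\Psi(Z)$, where $\Lambda'$ depends on $\Lambda$, $\psi$ and $\Psi$ only.
\end{oss}

For hypersurfaces a scalar threshold is enough.

\begin{lem}\label{hyplem}
Let $M\subset Q(R)$ be a closed hypersurface with reach at least $1$, and let
all $R_j\geq 1$. Then $M$ has a $C$-mask with threshold $\{1/2\}\subset\R$
which vanishes outside $Q(2R)$.
\end{lem}

\proof{.} The points lying inside an odd number of components of $M$ form a
region contained in $Q(R)$, whose boundary is $M$. Let $\sigma$ be the signed
distance from $M$, positive in this region. It is smooth on $B_1(M)$, and its
first and second derivatives are bounded by $C$ on $B_{1/2}(M)$. Fix a smooth
nondecreasing function $\phi$ with $\phi(t)=0$ for $t\leq-1/2$, $\phi(t)=1$
for $t\geq 1/2$ and $\phi(t)=1/2+t$ for $|t|\leq 1/4$. Then
$\phi\circ\sigma$ is the required mask.\cvd

\section{Mathematical preliminaries}\label{prelsec}

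\subsection{Real algebraic sets}\label{algsubsec}

We refer to \cite{BCR} for the following facts. Let $X\subset\R^n$ be an
algebraic set and let $q_1,\ldots,q_r$ generate the ideal of polynomials
vanishing on it. A function on $X$ is \emph{regular} if it is a quotient
$f/g$ of polynomials with $g$ nowhere zero on $X$. It extends to the regular
function $fg/(g^2+\sum q_i^2)$ on $\R^n$. If $X$ is nonsingular of
codimension $k$, then at each of its points $k$ of the $q_i$ have independent
differentials and generate the ideal of $X$ in the local ring. Finally, a
continuous semialgebraic function on a closed semialgebraic set has at most
polynomial growth.

We shall use two qualitative existence theorems. The first is a special case
of the relative Nash theorem of Akbulut and King \cite{AK81}.

\begin{teo}\label{AKteo}
Let $W_0$ be a closed smooth manifold and $V_0\subset W_0$ a closed
submanifold. There exist nonsingular real algebraic sets $V\subset W$ and a
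diffeomorphism $W\to W_0$ which takes $V$ onto $V_0$.
\end{teo}

The second is due to Banecki \cite[Theorem~1.4]{Ban}.

\begin{teo}\label{Banteo}
Let $W$ be a compact nonsingular real algebraic set and let
$N\geq\dim W+2$. Every smooth embedding $W\to\R^N$ can be approximated, in
the $C^\infty$ topology, by regular maps $j$ such that $j(W)$ is a nonsingular
algebraic subset of $\R^N$ and $j:W\to j(W)$ has a regular inverse.
\end{teo}

By isotopy extension \cite[Chapter~8]{Hir}, a sufficiently close
approximation is the composition of the given embedding with a diffeomorphism
of $\R^N$. This diffeomorphism may be taken to be the identity outside any
prescribed neighbourhood of the image of the embedding.

\subsection{The geometry of Thom maps}\label{thomsubsec}

Let $E$ be the Euclidean space of pairs $(A,v)$, where $A$ is a symmetric
matrix of order $n+1$, with the Hilbert--Schmidt norm, and $v\in\R^{n+1}$.
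Let $\G$ be the Grassmannian of orthogonal projections of $\R^{n+1}$ of rank
$k$. Fix a smooth function $\beta:[0,+\infty)\to[0,1]$ which is equal to $1$ on
$[0,1/4]$, positive on $[0,1/2)$ and zero elsewhere. We set
$$Y=\{\beta(|v|)(P,v)\,:\ P\in\G,\ Pv=v,\ |v|\leq 1/2\}\subset E.$$
Where $\beta(|v|)>0$, the pair $(P,v)$ is determined by its image, since the
trace of the matrix is $k\beta(|v|)$. The pairs with $|v|=1/2$ are sent to $0$.
Thus $Y$ is the Thom space of the tautological bundle on $\G$, with base
point $0$. We call $Y'$ the compact part of $Y$ corresponding to
$|v|\geq 1/10$.

If $\dist(A,\G)<1/2$, then $A$ has exactly $k$ eigenvalues greater than $1/2$,
and the projection $\Pi(A)$ onto the sum of their eigenspaces depends smoothly
on $A$. The set
$$Z_0=\{(A,v)\in B_{1/10}(\G\times\{0\})\,:\ \Pi(A)v=0\}$$
is a submanifold of $E$ of codimension $k$. We observe that
\begin{equation}\label{YZ}
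Y\cap\overline{Z_0}=\G\times\{0\}.
\end{equation}
In fact, if $\beta(|v|)(P,v)$ is within $1/10$ of $\G\times\{0\}$, then
$\beta(|v|)\geq 9/10$ and $|v|\leq 1/9$. Hence the point is $(P,v)$ itself,
and $\Pi(P)v=v$.

The set $\overline{Z_0}\setminus Z_0$ is compact. Its complement $U$ is an open
neighbourhood of $Y$, by \eqref{YZ}, and $Z_0$ is closed in $U$. We fix
$\delta$, $0<\delta\leq 1/10$, so small that
\begin{equation}\label{delta}
B_{7\delta}(Y)\subset U,\qquad \dist(Y',Z_0)\geq 2\delta,
\end{equation}
and that $|\Pi(A)-P|\leq 1/2$ whenever $P\in\G$ and $|A-P|\leq\delta$.

Let $M\subset\R^n$ be a closed submanifold of codimension $k$ with reach at
least $1$. We regard $\R^n$ as a subspace of $\R^{n+1}$ and denote by
$P_p\in\G$ the projection onto the normal space $N_pM\subset\R^n$. With
$u(x)=x-\pi_M(x)$, the \emph{Thom map} $f_M:\R^n\to Y$ is
$$f_M(x)=\beta(|u(x)|)\,(P_{\pi_M(x)},u(x))\quad\text{for }x\in B_1(M),
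\qquad f_M(x)=0\quad\text{otherwise}.$$

\begin{lem}\label{thomlem}
The map $f_M$ is smooth and $C$-Lipschitz. Moreover, there is a $C$-mask
$\tilde f_M$ for $M$ with threshold $Z_0$ which vanishes outside $B_1(M)$ and
satisfies $|\tilde f_M-f_M|\leq\delta$.
\end{lem}

\proof{.} On $B_1(M)$ we have
$D\pi_M(x)=(I-S_{u(x)})^{-1}(I-P_{\pi_M(x)})$, and the derivative of
$p\mapsto P_p$ is bounded by $C$. This gives the first statement. It also shows
that $|Du(x)-P_{\pi_M(x)}|\leq C|u(x)|$ on $B_{1/2}(M)$. Hence
$|Du(x)-Du(p)|\leq C|x-p|$ if $p\in M$ and $|x-p|\leq 1/4$. Writing
$f_M=(A,v)$, we infer that $\|v\|_M\leq C$.

Let $\tilde A$ be a mollification of $A$ at a fixed scale, smaller than $1/2$
and such that $|\tilde A-A|\leq\delta$. Then $\tilde f_M=(\tilde A,v)$
satisfies $\|\tilde f_M\|_M\leq C$ and maps $M$ into $Z_0$.

It remains to check \eqref{slope}. If $\dist(x,M)\geq 1/10$, then
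$f_M(x)\in Y'$, and $\dist(\tilde f_M(x),Z_0)\geq\delta$ by \eqref{delta}.
Otherwise $\tilde f_M(x)=(\tilde A(x),u(x))$ lies within $1/5$ of
$\G\times\{0\}$, and $|\Pi(\tilde A(x))u(x)|\geq|u(x)|/2$. The map
$(A,v)\mapsto\Pi(A)v$ is Lipschitz on the closed $1/5$-neighbourhood of
$\G\times\{0\}$ and vanishes on $Z_0$. Therefore
$\dist(\tilde f_M(x),Z_0)\geq c|u(x)|$.\cvd

\subsection{Uniform null-homotopies}

Admissibility enters the proof only through the following classical fact.

\begin{lem}\label{finitelem}
If $(n,k)$ is admissible and $k\geq 2$, then $Y$ is simply connected and
$\pi_j(Y)$ is finite for any $j\leq n$.
\end{lem}

\proof{.} We refer to \cite{MS} for the standard facts used here. With the
cells given by the Schubert decomposition, $Y$ is a finite subcomplex of
$MO(k)$ containing its $(n+1)$-skeleton. It has no cells of dimension
$1,\ldots,k-1$, so it is simply connected. The space $MO(k)$ is homotopy
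equivalent to the mapping cone of $BO(k-1)\to BO(k)$, and $H^*(BO(k);\Q)$ is
the polynomial ring on the Pontryagin classes
$p_1,\ldots,p_{\lfloor k/2\rfloor}$. The restriction to $H^*(BO(k-1);\Q)$ is
onto. Its kernel is zero if $k$ is odd, and is generated by $p_{k/2}$, of
degree $2k$, if $k$ is even. Hence the reduced homology groups of $Y$ are
finite in degrees at most $n$. We conclude by Serre's Hurewicz theorem modulo
finite groups.\cvd

A map $\R^n\to Y$ which vanishes outside a compact set defines an element of
$\pi_n(Y)$. The next result is a version of the theorem of Ferry and
Weinberger \cite{FW}. We give the proof in the form that we need.

\begin{prop}\label{FWprop}
Let $(n,k)$ be admissible, with $k\geq 2$. For any $L>0$ there is a modulus of
continuity $\omega$, depending on $n$ and $L$ only, with the following
property. Let all $R_j\geq 1$, and let $f:\R^n\to Y$ be $L$-Lipschitz, zero
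outside $Q(R)$ and trivial in $\pi_n(Y)$. Then there exists
$H:\R^n\times[0,1]\to Y$, with modulus of continuity $\omega$, such that
$H(\cdot,0)=f$, $H(\cdot,1)=0$ and $H(x,\cdot)=0$ for $x\notin Q(3R)$.
\end{prop}

\proof{.} Since $Y$ is a finite complex, there is a retraction
$\mathbf{r}:\overline{B_\sigma(Y)}\to Y$ for some $\sigma>0$, see
\cite[Appendix]{Hat}. Fix a finite $\sigma/2$-net of $Y$ containing $0$, and a
cubical grid in $\R^n$ of mesh $\ell\leq 1/2$ with $L\ell\sqrt n\leq\sigma/2$.
At each vertex replace the value of $f$ by a nearest point of the net, and
interpolate multilinearly. We obtain a map $f'$ with $|f'-f|\leq\sigma$. The
homotopy $\mathbf{r}((1-t)f+tf')$ has a fixed modulus of continuity and joins
$f$ to $f_1=\mathbf{r}\circ f'$. Up to translation, the restrictions of $f_1$
to the cells of the grid belong to a finite set independent of $f$ and $R$.

Let $Q'$ be a box made of cubes of the grid, with
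$Q(2R)\subset Q'\subset Q(3R)$. There is a null-homotopy $H_1$ of $f_1$ on
$Q'\times[0,1]$ which vanishes on $\partial Q'\times[0,1]$. We modify it on the
prisms $e\times[0,1]$, where $e$ is a cell of $Q'$, by induction on
$j=\dim e$.

Assume that, up to translation, the restrictions of $H_1$ to the prisms over
cells of dimension less than $j$ belong to a finite set independent of $f$ and
$R$. Then the same is true for its restrictions to the boundaries of the
prisms over $j$-cells. Let $j\leq n-1$. The extensions of one such boundary map
to the prism fall into at most $|\pi_{j+1}(Y)|$ homotopy classes relative to the
boundary. This number is finite by Lemma~\ref{finitelem}. We fix a
representative of each class, choosing the zero map when it belongs to the
class. We deform $H_1$ to these representatives on all prisms over $j$-cells.
By the homotopy extension property, the deformation extends to
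$Q'\times[0,1]$, keeping the boundary of this box fixed.

For $j=n$ no deformation is needed. We fix one extension of each boundary map
which has any, and we substitute it for $H_1$ on the corresponding prisms.

The resulting null-homotopy, extended by zero, is made of translates of
finitely many continuous maps. Hence it has a fixed modulus of continuity. We
concatenate the two homotopies.\cvd

\section{Relationship between a mask and the set it prints}\label{dirsec}

We begin with the blurring operator. Fix a real, even Schwartz function $T$ on
$\R^n$ such that $\int T=1$ and $\hat T$ is supported in $B_1$, and let
$T_s(x)=s^{-n}T(x/s)$. We convolve with $T_s$ in angular coordinates. This
gives rational functions which are controlled on the whole of $\R^n$, so that
no unwanted components appear far away.

\begin{prop}\label{blurprop}
Let all $R_j\geq 1$ and let $M\subset Q(R)$ be a closed submanifold. Let $y$ be
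a smooth vector-valued map which vanishes outside $Q(R)$, with
$\|y\|_M\leq\Lambda$. For $0<s\leq 1$, set
$$D_j=\lfloor R_j/s\rfloor,\qquad
\Delta(x)=\prod_{j=1}^n(4R_j^2+x_j^2)^{D_j}.$$
There is a real polynomial map $\mathcal P$, of degree at most $2D_j$ in $x_j$,
such that $y^s=\mathcal P/\Delta$ satisfies
\begin{equation}\label{blurest}
\begin{aligned}
&|y^s-y|\leq C\Lambda s\ \text{ on }\R^n,\qquad
|y^s-y|\leq C\Lambda s^2\ \text{ on }M,\\
&|Dy^s(x)-Dy(x)|\leq C\Lambda\,(s+\dist(x,M))\ \text{ for any }x\in\R^n.
\end{aligned}
\end{equation}
\end{prop}

\proof{.} Let $\theta_j(x)=2R_j\arctan(x_j/(2R_j))$. The map $\theta$ is a
$1$-Lipschitz diffeomorphism from $\R^n$ onto the interior of $Q(\pi R)$, and it
sends $Q(R)$ into itself. Its inverse has first and second derivatives bounded
by $C$ on $Q(2R)$. Let $\tilde y$ be the extension of $y\circ\theta^{-1}$ with
period $2\pi R_j$ in the $j$-th variable. It is smooth, and
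$|D\tilde y|\leq C\Lambda$. Moreover,
\begin{equation}\label{tildey}
|D\tilde y(\theta(p)+t)-D\tilde y(\theta(p))|\leq C\Lambda|t|
\quad\text{for any }p\in M,\ t\in\R^n.
\end{equation}
This follows from the chain rule if $|t|\leq 1$, and from the bound on
$D\tilde y$ otherwise.

We define $y^s=(\tilde y\ast T_s)\circ\theta$. The first estimate in
\eqref{blurest} holds because $\int|t||T_s(t)|\rmd t\leq Cs$. By
\eqref{tildey},
$$|\tilde y(\theta(p)-t)-\tilde y(\theta(p))+D\tilde y(\theta(p))t|
\leq C\Lambda|t|^2.$$
Since $\int tT_s(t)\rmd t=0$, this gives the second estimate. Let now $p\in M$
be nearest to $x$. By \eqref{tildey}, both $(D\tilde y\ast T_s)(\theta(x))$ and
$D\tilde y(\theta(x))$ are within $C\Lambda(s+|x-p|)$ of
$D\tilde y(\theta(p))$. This gives the third estimate.

Finally, $\tilde y\ast T_s$ is a real-valued combination of the exponentials
$\exp(\rmi\sum_j l_j\theta_j/R_j)$, with integers $|l_j|\leq D_j$, and
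$$(4R_j^2+x_j^2)^{D_j}\,\rme^{\rmi l_j\theta_j(x)/R_j}
=(2R_j+\rmi x_j)^{D_j+l_j}(2R_j-\rmi x_j)^{D_j-l_j}.$$
Thus $\Delta y^s$ is a polynomial map of the required degrees.\cvd

The next result is the counterpart, in arbitrary codimension, of the stability
of the printed pattern in \cite[Theorem~4.2]{RS}. What matters is that $s_0$
does not depend on the size or on the topology of $M$.

\begin{teo}\label{printteo}
Let $Z\subset\R^N$ be a closed submanifold of codimension $k$ and let
$\Lambda\geq 1$. There exist positive constants $s_0\leq 1$ and $C_0$, depending
on $n$, $Z$ and $\Lambda$ only, with the following property. Let $M\subset\R^n$
be a closed submanifold of codimension $k$ with reach at least $1/\Lambda$, and
let $F$ be a $\Lambda$-mask for $M$ with threshold $Z$. Let $0<s\leq s_0$ and
let $F':\R^n\to\R^N$ be a smooth map such that
\begin{equation}\label{close}
\begin{aligned}
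&|F'-F|\leq\Lambda s\ \text{ on }\R^n,\qquad
|F'-F|\leq\Lambda s^2\ \text{ on }M,\\
&|DF'(x)-DF(x)|\leq\Lambda\,(s+\dist(x,M))\ \text{ for any }x\in\R^n.
\end{aligned}
\end{equation}
Then $F'$ is transverse to $Z$ and $(F')^{-1}(Z)=M_\xi$, where $\xi$ is a smooth
normal field with
$$|\xi|\leq C_0s^2<1/\Lambda,\qquad|D\xi|\leq C_0s.$$
Moreover, $\xi(p)=0$ at any $p\in M$ such that $F'(p)\in Z$.
\end{teo}

\proof{.} In this proof the constants depend on $n$, $Z$ and $\Lambda$. Near
each of its points $z$, $Z$ is a graph over $T_zZ$. By compactness there are
$r>0$ and submersions $\Gamma_z:B_r(z)\to N_zZ$, with zero set $Z\cap B_r(z)$,
such that $D\Gamma_z(z)$ is the orthogonal projection and
$|D^2\Gamma_z|\leq C$.

Fix $p\in M$, and let $z=F(p)$ and $L=D\Gamma_z(z)DF(p)$. Since
$F(M)\subset Z$, $L$ vanishes on $T_pM$. For $v\in N_pM$ and small $t>0$ we
have
$$\dist(p+tv,M)=t|v|,\qquad\dist(F(p+tv),Z)=t|Lv|+o(t).$$
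By \eqref{slope}, $L$ restricts to an isomorphism $N_pM\to N_zZ$, whose inverse
$L^{-1}$ has norm at most $\Lambda$.

If $t_0<1/(2\Lambda)$ and $s_0$ are small, then $h=\Gamma_z\circ F'$ is defined
on the closed ball of radius $t_0$ about $p$. There, by \eqref{close} and
$\|F\|_M\leq\Lambda$,
\begin{equation}\label{hest}
|h(p)|\leq Cs^2,\qquad|Dh(x)-L|\leq C(s+|x-p|).
\end{equation}
We fix $t_0$, and then $s_0$, so small that
$$C(s_0+t_0)\leq 1/(2\Lambda),\qquad \Lambda Cs_0^2\leq t_0/4,\qquad
\Lambda^2s_0<t_0.$$
Then $v\mapsto v-L^{-1}h(p+v)$ maps the disc $\{v\in N_pM:|v|\leq t_0\}$ into
itself and is a contraction with constant $1/2$. Hence this disc contains
exactly one $\xi(p)$ such that $F'(p+\xi(p))\in Z$, and
$|\xi(p)|\leq 2\Lambda|h(p)|\leq Cs^2$. In particular $\xi(p)=0$ if
$F'(p)\in Z$.

If $\dist(x,M)\geq t_0$, then $\dist(F(x),Z)\geq t_0/\Lambda>\Lambda s$, so
$F'(x)\notin Z$. Therefore $(F')^{-1}(Z)=M_\xi$. At $x=p+\xi(p)$ the restriction
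of $Dh(x)$ to $N_pM$ is invertible. It follows that $F'$ is transverse to $Z$,
and that $\pi_M:M_\xi\to M$ is a bijective local diffeomorphism. Thus $\xi$ is
smooth.

Let $w\in T_pM$. The tangential part of $D\xi(p)w$ is $-S_{\xi(p)}w$, whose
length is at most $Cs^2|w|$. Its normal part is that of $w'=w+D\xi(p)w$. Since
$Dh(x)w'=0$, by \eqref{hest} this part has length at most
$\Lambda|Lw'|\leq Cs|w'|$. We obtain
$$|D\xi(p)w|\leq Cs^2|w|+Cs\,(|w|+|D\xi(p)w|),$$
and we conclude by reducing $s_0$ once more.\cvd

\section{Analysis of the degree problem}\label{mainsec}

\subsection{A finite list of algebraic thresholds}

We now show that a fixed finite list of thresholds suffices for all
submanifolds. Each mask also prints an auxiliary algebraic set $X$, which
compensates the cobordism class of $M$.

\begin{teo}\label{thresholdteo}
Let $(n,k)$ be admissible, with $k\geq 2$. There exist constants $N$, $R_0$,
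$\Lambda$ and a finite list of triples $(Z,X,\Phi)$, depending on $n$ and $k$
only, with the following properties.

In each triple, $Z\subset\R^N\setminus\{0\}$ and $X\subset B_{R_0}\subset\R^n$
are compact nonsingular algebraic sets of codimension $k$, and
$\Phi:B_{R_0+2}\to\R^N$ is a smooth map whose restriction to $X$ is a regular
map into $Z$.

Let all $R_j\geq 1$, and let $M\subset Q(R)\cap\{x_1\geq R_0+4\}$ be a closed
submanifold of codimension $k$ with reach at least $1$. Then, for one of the
triples, there is a $\Lambda$-mask $F$ for $M\cup X$ with threshold $Z$ such
that $F=\Phi$ on $B_{R_0+2}$ and $F=0$ outside $Q(\Lambda R)$.
\end{teo}

\proof{.} We divide the proof into four steps.

\smallskip
\emph{Step 1. Compensation.} By Lemma~\ref{finitelem}, the group $\pi_n(Y)$ is
finite. For each class $\alpha$ represented by the Thom map of some closed
submanifold of codimension $k$ with reach at least $1$, we fix one such
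submanifold $M_\alpha$. Let $\tau$ be a reflection of $\R^n$ and let
$X_\alpha=\tau(M_\alpha)$. We choose $R_0$ so that
$\overline{B_1(X_\alpha)}\subset B_{R_0}$ for all $\alpha$.

Given $M$ as in the statement, let $\alpha$ be the class of $f_M$ and set
$$f=f_M+f_{M_\alpha}\circ\tau,\qquad
w_0=\tilde f_M+\tilde f_{M_\alpha}\circ\tau.$$
In each sum the two supports are separated by a slab of width $3$. Hence $f$
takes values in $Y$, is $C$-Lipschitz and represents $\alpha-\alpha=0$. By
Lemma~\ref{thomlem}, $w_0$ is a $C$-mask for $M\cup X_\alpha$ with threshold
$Z_0$, and $|w_0-f|\leq\delta$. Both maps vanish outside $Q(CR)$.

\smallskip
\emph{Step 2. The mask.} We apply Proposition~\ref{FWprop} to $f$, and we record
the null-homotopy $H$ in additional components of the mask. Fix an integer
$J\geq 2$ with $\omega(1/J)\leq\delta$. It is independent of $M$ and $R$. For
$1\leq i\leq J-1$, let $w_i$ be a mollification of $H(\cdot,i/J)$ at scale
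$1/J$. Then $\|w_i\|_{C^2}\leq C$ and $|w_i-H(\cdot,i/J)|\leq\delta$.

As $M$ and $R$ vary, the maps $w=(w_1,\ldots,w_{J-1})$ form a precompact set in
$C^0(\overline{B}_{R_0+3})$. We select finitely many of them so that each $w$
is within $\delta$, on this ball, of a selected map $w^*$. Fix a cut-off
function $\zeta$, with values in $[0,1]$, equal to $1$ on $B_{R_0+2}$ and
supported in $B_{R_0+3}$. We replace $w$ by $w+\zeta(w^*-w)$, keeping the same
name, and we define
$$F_0(x)=(w_0(x),w_1(x),\ldots,w_{J-1}(x),\zeta(x)x)\in E^J\times\R^n=\R^N.$$
Then $\|F_0\|_{M\cup X_\alpha}\leq C$, and $F_0$ vanishes outside $Q(CR)$. The
restriction $\Phi_0$ of $F_0$ to $B_{R_0+2}$ is an embedding, thanks to the last
component, and only finitely many pairs $(\alpha,\Phi_0)$ occur.

We write the points of $\R^N$ as $z=(z_0,\ldots,z_{J-1},z')$ and we put
$z_J=0$. Since $|w_i-H(\cdot,i/J)|\leq 2\delta$ for $0\leq i<J$, the map $F_0$
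takes values in the compact set
$$K=\{z\,:\ |z'|\leq R_0+3,\ \dist(z_i,Y)\leq 2\delta,\
|z_i-z_{i+1}|\leq 5\delta\ \text{ for }0\leq i<J\}.$$
This is a space of broken paths ending at the base point, like those used in
Morse theory \cite{Mil}. It contains $0$ and does not depend on $M$.

\smallskip
\emph{Step 3. A smooth threshold.} Let $O\supset K$ be the bounded open set
defined in the same way, with the strict bounds $R_0+4$, $3\delta$ and
$6\delta$. For $z\in O$, all segments $[z_i,z_{i+1}]$ lie in $U$, by
\eqref{delta}. Let $\vartheta:\R^N\to[0,1]$ be smooth, equal to $0$ near $K$ and
to $1$ outside a compact subset of $O$. Let $\phi_0,\ldots,\phi_J$ be a smooth
partition of unity on $[0,1]$ subordinate to the intervals $|t-i/J|<1/J$. The
map
$$\gamma(z)=\sum_{i=0}^J\phi_i(\vartheta(z))\,z_i$$
is smooth from $\R^N$ to $U$. Near $K$ it is the submersion $z\mapsto z_0$. Near
$\R^N\setminus O$ it is equal to $0\notin Z_0$. Since $Z_0$ is closed in $U$,
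the relative transversality theorem allows us to make $\gamma:\R^N\to U$
transverse to $Z_0$ without changing it near $K\cup(\R^N\setminus O)$.

Then $Z_1=\gamma^{-1}(Z_0)$ is a closed submanifold of $\R^N$ of codimension
$k$. It is independent of $M$ and does not contain $0$. For some $r_0>0$, a point
$z\in B_{r_0}(K)$ belongs to $Z_1$ if and only if $z_0\in Z_0$. Hence
$$\dist(z,Z_1)\geq\min\{r_0,\dist(z_0,Z_0)\}\quad\text{for any }z\in K.$$
By Steps 1 and 2, $F_0$ is a $C$-mask for $M\cup X_\alpha$ with threshold $Z_1$.

\smallskip
\emph{Step 4. Algebraic thresholds.} We treat each of the finitely many pairs
$(\alpha,\Phi_0)$ once and for all. The set $\Phi_0(X_\alpha)$ is a closed
submanifold of $Z_1$. By Theorem~\ref{AKteo}, there are nonsingular algebraic
sets $V\subset W$ and a diffeomorphism $\kappa:W\to Z_1$ with
$\kappa(V)=\Phi_0(X_\alpha)$. The two embeddings
$$\kappa:W\to\R^N,\qquad\Phi_0^{-1}\circ\kappa|_V:V\to\R^n$$
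have codimension $k\geq 2$. Let $j_W$ and $j_V$ be close approximations of them
given by Theorem~\ref{Banteo}. We may write
$$j_W=\Psi\circ\kappa,\qquad j_V=\psi\circ\Phi_0^{-1}\circ\kappa|_V.$$
Here $\Psi$ is a diffeomorphism of $\R^N$ which fixes $0$ and is the identity
outside a compact set, and $\psi$ is a diffeomorphism of $\R^n$ which is the
identity outside $B_{R_0}$. We set
$$Z=j_W(W),\qquad X=j_V(V),\qquad\Phi=\Psi\circ\Phi_0\circ\psi^{-1}.$$
On $X$ we have $\Phi=j_W\circ j_V^{-1}$, which is a regular map into $Z$. These
are the triples of the list.

Finally, $\psi(M\cup X_\alpha)=M\cup X$. Since only finitely many $\Psi$ and
$\psi$ are used, Remark~\ref{diffeooss} shows that
$F=\Psi\circ F_0\circ\psi^{-1}$ has the required properties, with $\Lambda$
independent of $M$ and $R$.\cvd

\subsection{Removal of the auxiliary set}

We fix a triple $(Z,X,\Phi)$ of Theorem~\ref{thresholdteo}. As the list is
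finite, constants depending on the triple are bounded in terms of $n$. We shall
blur the mask in such a way that $X$ is printed exactly, so that it can be
divided out of the equations.

Let $q_1,\ldots,q_r$ generate the ideal of $X$, let $q=\sum q_i^2$, and let
$\iota:\R^n\to\R^N$ be a regular extension of $\Phi|_X$. For a positive integer
$\mu$ we set
$$\chi=\frac{1}{1+(1+|x|^2)^\mu q},\qquad e_0=1-\chi,\qquad
e_i=\chi q_i\quad(1\leq i\leq r).$$
Outside $B_{R_0}$, the functions $1/q$, $q_i$, $\iota$ and their derivatives have
polynomial growth. Hence $\chi$ and its derivatives up to order $2$ are
$O(|x|^{b-2\mu})$ at infinity, with $b$ independent of $\mu$. We fix $\mu$ so
large that $\chi$, $\chi\iota$ and $\chi q_i$ tend to zero at infinity, together
with their derivatives up to order $2$. Then all the $e_i$ are bounded in $C^2$
and vanish on $X$, and $e_0\geq c$ outside $B_{R_0}$.

For $x\in\R^n$ and $y=(y_0,\ldots,y_r)\in(\R^N)^{r+1}=\R^{N'}$, let
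$$\Theta(x,y)=\chi(x)\iota(x)+\sum_{i=0}^re_i(x)\,y_i.$$
This is a regular map, and
\begin{equation}\label{frozen}
\Theta(x,y)=\Phi(x)\in Z\quad\text{for any }x\in X,\ y\in\R^{N'}.
\end{equation}

\begin{lem}\label{factorlem}
Let $M$ and $F$ be as in Theorem~\textnormal{\ref{thresholdteo}}, for the given
triple. There is a smooth map $y:\R^n\to\R^{N'}$, vanishing outside $Q(CR)$ and
with $\|y\|_{M\cup X}\leq C$, such that $x\mapsto\Theta(x,y(x))$ is a $C$-mask
for $M\cup X$ with threshold $Z$.
\end{lem}

\proof{.} Fix a cut-off function $\zeta_0$, equal to $1$ on $B_{R_0+1}$ and
supported in $B_{R_0+2}$. The map $\Phi-\chi\iota$ vanishes on $X$. Near a point
of $X$, $k$ of the functions $e_1,\ldots,e_r$ are part of a system of
coordinates and have $X$ as their zero set. Near any other point, one of these
functions does not vanish. By Hadamard's lemma and a partition of unity,
$$\zeta_0\,(\Phi-\chi\iota)=\sum_{i=1}^re_iy_i,$$
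where $y_1,\ldots,y_r$ are smooth, are supported in $B_{R_0+2}$ and depend on the
triple only.

Take a box $Q'=Q(CR)$ which contains $B_{R_0+2}$ and the support of $F$, and
outside which $|\chi\iota|\leq\dist(0,Z)/2$. Since $0\notin Z$, it contains
$M\cup X$. Let $\zeta_1$ be a cut-off function with values in $[0,1]$, equal to
$1$ on $Q'$, supported in $2Q'$ and with $\|\zeta_1\|_{C^2}\leq C$. We set
$$y_0=\zeta_1(1-\zeta_0)(F-\chi\iota)/e_0.$$
By the product rule, $y$ and $\Theta(\cdot,y(\cdot))$ are bounded by $C$ in the
norm $\|\cdot\|_{M\cup X}$. On $Q'$ we have $\Theta(x,y(x))=F(x)$. Outside $Q'$
this map is equal to $(1-\zeta_1)\chi\iota$, whose distance from $Z$ is at least
$\dist(0,Z)/2$. Thus \eqref{slope} holds everywhere.\cvd

\begin{lem}\label{removelem}
There exist polynomials $h_1,\ldots,h_l$ in $(x,y)$, depending on the triple
only, with the following property. Let $y:\R^n\to\R^{N'}$ be any smooth map such
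that $F'(x)=\Theta(x,y(x))$ is transverse to $Z$. Then the common zero set of the
functions $h_i(x,y(x))$ is $(F')^{-1}(Z)\setminus X$, and their Jacobian matrix
has rank $k$ on it.
\end{lem}

\proof{.} The ring $\mathcal R$ of regular functions on $\R^n\times\R^{N'}$ is a
localization of the polynomial ring, so it is Noetherian. Let $g_1,\ldots,g_t$
generate the ideal of $Z$, and consider the ideals of $\mathcal R$
$$\mathfrak a=(g_1\circ\Theta,\ldots,g_t\circ\Theta),\qquad
\mathfrak q=(q_1,\ldots,q_r).$$
The second one consists of all regular functions vanishing on $X\times\R^{N'}$,
as one sees by expanding the numerators in powers of $y$. Hence
$\mathfrak a\subset\mathfrak q$, by \eqref{frozen}. Let $h_1,\ldots,h_l$ be
polynomials generating the ideal
$$(\mathfrak a:\mathfrak q)=\{h\in\mathcal R\,:\ h\mathfrak q\subset\mathfrak a\}.$$
This operation commutes with localization. We fix $x\in\R^n$ and work in the
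local ring at $(x,y(x))$, whose maximal ideal we call $\mathfrak m$.

Let $x\notin X$. Then $\mathfrak q$ is the unit ideal, so
$(\mathfrak a:\mathfrak q)=\mathfrak a$. Near $x$, each of the two families
$h_i(\cdot,y(\cdot))$ and $g_i\circ F'$ is a combination of the other with smooth
coefficients. They therefore have the same zeros, and the same Jacobian rank at
these zeros. For the second family the rank is $k$, because $Z$ is nonsingular
and $F'$ is transverse to it.

Let $x\in X$. Then $F'(x)\in Z$ and, by transversality, $k$ of the functions
$g_i\circ\Theta$ are linearly independent modulo $\mathfrak m^2$. They lie in
$\mathfrak q\subset\mathfrak m$, so they are independent in
$\mathfrak q/\mathfrak m\mathfrak q$. This space has dimension at most $k$,
because $\mathfrak q$ is locally generated by $k$ elements. By Nakayama's lemma,
$\mathfrak a=\mathfrak q$ in the local ring. Hence $(\mathfrak a:\mathfrak q)$ is
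the unit ideal there, and some $h_i$ does not vanish at $(x,y(x))$.\cvd

\subsection{The degree bound}

We can now prove our main result. It estimates the degree in each variable
separately.

\begin{teo}\label{finalteo}
Let $(n,k)$ be admissible. There is a constant $C$, depending on $n$ only, with
the following property. Let $M\subset Q(R)$ be a closed submanifold of $\R^n$ of
codimension $k$ with reach at least $\rho$, where $0<\rho\leq\min_jR_j$, and let
$0<\varepsilon\leq 1/2$. Then there is a smooth normal field $\xi$ on $M$, with
$$|\xi|\leq\varepsilon^2\rho,\qquad|D\xi|\leq\varepsilon,$$
such that $M_\xi$ has nonsingular equations $g_1,\ldots,g_l$, $l\leq C$,
satisfying
$$\deg_{x_j}g_i\leq\frac{CR_j}{\varepsilon\rho}\quad\text{for any }i\text{ and }j.$$
In particular, $M$ is isotopic in $\R^n$ to the nonsingular algebraic set $M_\xi$.
\end{teo}

\proof{.} By a dilation we may assume that $\rho=1$. We shall take
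$s=c\varepsilon$, with $c$ small enough.

Let $k=1$. We apply Proposition~\ref{blurprop} to the mask $F$ of
Lemma~\ref{hyplem}, and then Theorem~\ref{printteo} to $F$ and
$F'=F^s=\mathcal P/\Delta$. The polynomial $2\mathcal P-\Delta$ is a nonsingular
equation for the graph $M_\xi$, and all the estimates follow.

Let $k\geq 2$. After a translation in the direction of $x_1$, and after
multiplying $R_1$ by a bounded factor, we may apply
Theorem~\ref{thresholdteo}. Let $(Z,X,\Phi)$ be the corresponding triple and let
$y$ be as in Lemma~\ref{factorlem}. The distance between $M$ and $X$ is at least
$4$, and $X$ belongs to a finite list. Hence the reach of $M\cup X$ is bounded
from below in terms of $n$.

Let $y^s=\mathcal P/\Delta$ be given by Proposition~\ref{blurprop}, applied with
$M\cup X$ and the box $Q(CR)$, and let $F'(x)=\Theta(x,y^s(x))$. We have
$$F'(x)-\Theta(x,y(x))=\sum_{i=0}^re_i(x)\,(y_i^s(x)-y_i(x)).$$
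The $e_i$ are bounded in $C^2$, so \eqref{blurest} implies \eqref{close}, for the
submanifold $M\cup X$ and a constant depending on $n$ only. By
Theorem~\ref{printteo}, $F'$ is transverse to $Z$, and $(F')^{-1}(Z)$ is the graph
of a normal field $\xi$ on $M\cup X$, with $|\xi|\leq\varepsilon^2$ and
$|D\xi|\leq\varepsilon$. By \eqref{frozen}, $\xi$ vanishes on $X$. Therefore
$(F')^{-1}(Z)\setminus X=M_\xi$.

Let $\nu$ be the largest degree of the polynomials $h_i$ of
Lemma~\ref{removelem}. By that lemma, and since $\Delta>0$, the polynomials
$$\Delta(x)^\nu\,h_i\bigl(x,\mathcal P(x)/\Delta(x)\bigr),\quad i=1,\ldots,l,$$
are nonsingular equations for $M_\xi$. Their degree in $x_j$ is at most
$\nu+2\nu D_j$, where $D_j\leq CR_j/s$. Since $\nu$ and $l$ depend on the triple
only, the proof is complete.\cvd

The pairs which are not admissible are covered by the following quantitative
form of \cite[Theorem~B]{AK92}.

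\begin{cor}\label{allcor}
Let $k$ be even, and let $M\subset Q(R)$ be a closed submanifold of $\R^n$ of
codimension $k$ with reach at least $\rho$, where $0<\rho\leq\min_jR_j$. Then
$M\times\{0\}$ is isotopic in $\R^{n+1}$ to a submanifold having nonsingular
equations of degree at most $CR_j/\rho$ in $x_j$, $j\leq n$, and at most $C$ in
$x_{n+1}$.
\end{cor}

\proof{.} The submanifold $M\times\{0\}$ has odd codimension and the same reach
as $M$. We apply Theorem~\ref{finalteo} with $R_{n+1}=\rho$ and
$\varepsilon=1/2$.\cvd

A standard count of components shows that these bounds cannot be improved, even
if we ask only for a homeomorphic algebraic set.

\begin{prop}\label{lowerprop}
For any $k$ and any $\rho$, $0<\rho\leq\min_jR_j$, there is a closed submanifold
$M\subset Q(R)$ of codimension $k$, with reach at least $\rho$, having the
following property. If an algebraic subset of $\R^{n'}$ is homeomorphic to $M$ and
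is defined by polynomials of degree at most $d_j$ in $x_j$, with $d_j\geq 1$, then
$$2^{n'}n'!\prod_{j=1}^{n'}d_j\geq\prod_{j=1}^n\frac{R_j}{5\rho}.$$
\end{prop}

\proof{.} Let $M$ be a union of round $m$-spheres of radius $\rho$, centred at
the points of $4\rho\mathbb Z^n$ such that $|x_j|\leq R_j-\rho$ for all $j$. Its
reach is at least $\rho$, and it has at least $\prod_jR_j/(5\rho)$ components.

Let $S$ be the sum of the squares of the given polynomials. The components of
its zero set have disjoint compact neighbourhoods, on whose boundaries $S>0$. If
$b$ is a small regular value of $\nabla S$, then $S(x)-b\cdot x$ has an interior
minimum in each neighbourhood. This minimum is a nondegenerate solution of
$\nabla S=b$. By B\'ezout's theorem in $(\mathbb{CP}^1)^{n'}$, there are at most
$n'!\prod_j(2d_j)$ such solutions.\cvd

With $R_1=\cdots=R_n=1$ and $n'=n$, Theorem~\ref{finalteo} and
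Proposition~\ref{lowerprop} prove \eqref{answer}. With $n'=n+1$ we see that, for
bounded degree in $x_{n+1}$, the other degrees in Corollary~\ref{allcor} have the
optimal order as well.

We end with an application to manifolds which are not given with an embedding.

\begin{cor}
Let $M$ be a closed Riemannian manifold of dimension $m\geq 1$, with sectional
curvatures in $[-1,1]$, injectivity radius at least $1$ and volume $V\geq 2$. For
any $n>2m$, $M$ is diffeomorphic to a submanifold of $\R^n$ having nonsingular
equations of degree at most
$$d=CV^{1/(n-m)}(\log V)^{2m+2}.$$
Its Zariski closure in $\mathbb C^n$ has degree at most
$CV(\log V)^{(2m+2)(n-m)}$.
\end{cor}

\proof{.} By the theorem of Manin and Weinberger \cite[Theorem~3.1]{MW}, $M$ embeds
smoothly, with reach at least $1$, in a ball of $\R^n$ of radius
$CV^{1/(n-m)}(\log V)^{2m+2}$. We apply Theorem~\ref{finalteo}. Since the equations
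are nonsingular, each irreducible component of the Zariski closure is a component
of the complex zero set of $n-m$ generic linear combinations of them. By B\'ezout's
inequality, the sum of the degrees of these components is at most $d^{n-m}$.\cvd

\section{Discussion}\label{discsec}

We have shown that the degree in the Nash--Tognoli theorem grows linearly with the
inverse of the reach. All the dependence on the submanifold is carried by a mask,
and the degree comes from the bandwidth needed to resolve this mask. The algebraic
constructions are performed once, on finitely many thresholds. For this reason the
constant $C(n)$ is not explicit.

When $k$ is even and $n\geq 2k$ our bound requires one more variable, and we have
not determined the order of $d_{n,k}(\rho)$ in $\R^n$ itself. Surfaces in $\R^4$
show why a different method would be needed. Let $Z\subset\R^N$ be a closed
submanifold of codimension $2$. The square of a twisted Thom form of its normal
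bundle is an ordinary closed $4$-form on $\R^N$, hence it is exact. The integral of
its pull-back by a mask for $M$ is the normal Euler number of $M$. By Stokes'
theorem, for fixed $Z$ and $\Lambda$ this number is $O(R^3)$ if $M$ lies in a cube
of side $R$. On the other hand, about $R^4$ translates of a fixed projective plane
in $\R^4$ fit in such a cube with reach bounded from below, and their normal Euler
numbers add up to a quantity of order $R^4$. This excludes a finite list of compact
nonsingular thresholds, but it does not exclude a linear bound obtained by other
means.

\end{document}
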